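\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ab}{Ab}

\title{Higgs fields and the strict Chern--Hopf--Thurston inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a projective manifold of dimension $n$ with a large complex local system whose algebraic monodromy group is semisimple. We prove that $(-1)^n\chi(X)>0$, and we obtain the corresponding strict inequality for subvarieties and perverse sheaves. This settles in characteristic zero a conjecture of Deng--Wang \cite{DW}, who proved the non-strict inequality. It follows that an aspherical compact K\"ahler manifold with complex linear fundamental group has Euler characteristic zero exactly when this group has a nontrivial abelian normal subgroup.
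\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Background}

The Chern--Hopf--Thurston conjecture asks whether a closed aspherical manifold $X$ of real dimension $2n$ satisfies $(-1)^n\chi(X)\geqslant0$. Gromov \cite{Gr} proved the strict inequality for K\"ahler hyperbolic manifolds. Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} proved the non-strict one for K\"ahler manifolds of nonpositive curvature. Equality occurs for tori. More generally, Rosset \cite{Ro} showed that $\chi(X)=0$ as soon as $\pi_1(X)$ has a nontrivial abelian normal subgroup.

For projective manifolds, Liu--Maxim--Wang \cite{LMW} and Arapura--Wang \cite{AW} extended the question to perverse sheaves. If $Z\subset X$ is an irreducible subvariety with conormal variety $T^*_ZX$, put
\begin{equation}\label{e:def}
e(Z)=T^*_ZX\cdot T^*_XX .
\end{equation}
This integer is $(-1)^{\dim Z}$ times the Euler characteristic of the local Euler obstruction of $Z$. In particular $e(Z)=(-1)^{\dim Z}\chi(Z)$ when $Z$ is smooth. By Kashiwara's index theorem \cite{Ka}, the Euler characteristic of a perverse sheaf is a combination of the $e(Z)$ with nonnegative coefficients.

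Let $\rho\colon\pi_1(X)\to\GL_r(K)$ be a representation. We denote by $H_Z$ the identity component of the Zariski closure of the monodromy of $\rho$ on a resolution of $Z$. We call $\rho$ \emph{large on $Z$} if $H_{Z'}\neq1$ for every irreducible $Z'\subset Z$ of positive dimension, and \emph{large} if it is large on $X$.

Deng--Wang \cite{DW} proved that $e(Z)\geqslant0$ for all $Z$ when $X$ has a large representation over some field. In \cite[\S\,1.2]{DW} they conjectured that \emph{the inequality is strict if $H_Z$ is semisimple for every subvariety $Z$ of positive dimension}. Euler characteristics of perverse sheaves on ball quotients were studied recently by Akdenizli--Memariansorkhabi \cite{AM}. As far as we know, the conjecture has remained open, even for $Z=X$.

\subsection{The strict positivity}

We prove the conjecture over $\C$. The semisimplicity is only required for the subvariety under consideration.

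\begin{theo}\label{t1}
Let $X$ be a projective manifold, $\rho\colon\pi_1(X)\to\GL_r(\C)$ a representation and $Z\subset X$ an irreducible subvariety. If $\rho$ is large on $Z$ and $H_Z$ is semisimple, then $e(Z)>0$.

Consequently, if $\rho$ is large, then $\chi(X,\mathcal P)>0$ for every perverse sheaf $\mathcal P$ whose support has an irreducible component $Z$ with $H_Z$ semisimple.
\end{theo}

Since $\pi_1(X)$ is finitely generated, this covers all fields of characteristic zero. Our method uses harmonic metrics, and we do not treat the conjecture in positive characteristic.

Theorem \ref{t1} comes from a more precise statement. Let $\Ab(Z)$ be the union of the irreducible subvarieties $Z'\subset Z$ of positive dimension for which $H_{Z'}$ is abelian.

\begin{theo}\label{t2}
Let $X$ be a projective manifold and let $\rho\colon\pi_1(X)\to\GL_r(\C)$ be semisimple and large on $Z$. If $\Ab(Z)$ has measure zero in $Z$, then $e(Z)>0$.
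\end{theo}

\subsection{A converse of Rosset's theorem}

The case $Z=X$ extends to K\"ahler manifolds, and in the aspherical case it decides exactly when the Euler characteristic vanishes.

\begin{theo}\label{t3}
Let $X$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item If $X$ has a large complex representation with $H_X$ semisimple, then $(-1)^n\chi(X)>0$.
\item Assume that $X$ is aspherical and that $\pi_1(X)$ embeds in some $\GL_r(\C)$. Then $(-1)^n\chi(X)>0$ if and only if $\pi_1(X)$ has no nontrivial abelian normal subgroup. Otherwise $\chi(X)=0$.
\end{enumerate}
\end{theo}

\subsection{Main techniques}

\subsubsection{Replacing matrices by symbols}
The starting point is the method of Bismut--Ma--Zhang \cite{BMZ}, in the form developed by Ma \cite{Ma}. There, the self-adjoint part $\theta^{\mathfrak p}$ of a flat connection acts on a sequence of flat bundles by Toeplitz operators. Replacing these operators by their symbols $\langle\mu,\theta^{\mathfrak p}\rangle$ turns a matrix-valued local index density into the average over $\mu$ of a Berezin integral with commuting coefficients. Those papers assume that the symbol never vanishes, and this forces acyclicity.

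We apply the same replacement to the Euler form, and we look at what happens where the symbol does vanish. For a pluriharmonic metric, the Berezin integral turns out to be the determinant of a \emph{quaternionic} matrix, so it has a sign (Theorem \ref{t:gauss}). We average against a Gaussian measure instead of a coadjoint orbit. The formula is then exact, and no asymptotic estimate from \cite{BMZ,Ma} is needed. The density is positive wherever the Higgs field $\theta$ has no \emph{normal direction}, that is, no $v\neq0$ with $[\theta(v),\theta(v)^*]=0$.

\subsubsection{Conormal cycles}
To deal with the singularities of $Z$ and with the points where $\theta$ is not injective, we pull back $T^*_ZX$ by the transpose of $\theta$. This is modelled on the use of Gauss maps by Franecki--Kapranov \cite{FK} and of period maps in \cite{AW,DW}.

\subsubsection{Higgs fields without normal directions}
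The known positivity results for large representations \cite{Ey,DW} combine harmonic maps to symmetric spaces with harmonic maps to buildings. The latter are locally flat almost everywhere, so they would contribute only normal directions to our formula. We therefore show that Higgs fields alone suffice (Theorem \ref{t:enough}). The proof uses a factorization argument in the spirit of Mok \cite{Mok} and Zuo \cite{Zuo}. It also uses a relative form of the counting argument with companions of Esnault--Groechenig \cite{EG} and de Jong--Esnault \cite{dJE}.

\subsection{Organization of the paper}

Section \ref{s1} collects facts on harmonic bundles and studies normal directions. Section \ref{s2} gives the formula for the Euler form and a lower bound for $e(Z)$. Section \ref{s3} proves an integrality statement. Section \ref{s4} uses it to find Higgs fields with algebraic leaves. Section \ref{s5} contains the proofs of Theorems \ref{t1}--\ref{t3}.

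Manifolds are connected. From now on, local systems are complex unless stated otherwise, and tangent vectors are of type $(1,0)$. The \emph{algebraic monodromy} of a local system is the identity component of the Zariski closure of its monodromy group.

\section{Harmonic bundles}\label{s1}

This section is preparatory. We recall the Corlette--Simpson theory in \S\,\ref{s1a}, and in \S\,\ref{s1b} we show that semisimple algebraic monodromy restricts the normal directions.

\subsection{Pluriharmonic metrics}\label{s1a}

Let $V$ be a semisimple local system on a projective manifold $Y$. By \cite{Co,Si}, it has a real analytic pluriharmonic metric. Its flat connection splits as $\nabla^u+\theta+\theta^*$, where $\nabla^u$ is the Chern connection of a holomorphic structure on $V$. The Higgs field $\theta=\theta_V$ is a holomorphic $1$-form with values in $\End V$. If $R^V$ is the curvature of $\nabla^u$, then
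\begin{equation}\label{e:harm}
\nabla^u\theta=0,\qquad[\theta(v),\theta(w)]=0,\qquad R^V(v,\bar w)=-[\theta(v),\theta(w)^*].
\end{equation}
We use the following facts from \cite[\S\S\,1, 2, 4]{Si}.
\begin{enumerate}
\item[(H1)] These structures are compatible with direct sums, tensor products, duals and pullbacks. In particular, pullbacks of semisimple local systems are semisimple. Flat sections are annihilated by $\nabla^u$, $\theta$ and $\theta^*$, and flat subbundles inherit the three operators. We have $\theta=0$ if and only if the monodromy is relatively compact.
\item[(H2)] For $|\lambda|=1$, the connection $\nabla^u+\lambda\theta+\bar\lambda\theta^*$ defines a semisimple local system $V_\lambda$, continuous in $\lambda$. By (H1), $V$ and $V_\lambda$ have the same flat endomorphisms on every finite \'etale cover.
\item[(H3)] If $V_\lambda\cong V$ for all $\lambda$, then $V$ underlies a polarized complex variation of Hodge structure. The differential of its period map is $\theta$.
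\end{enumerate}

\subsection{Normal directions}\label{s1b}

We call a tangent vector $v$ \emph{normal} if $\theta(v)$ commutes with $\theta(v)^*$. Vectors in $\ker\theta$ are normal. The adjoint of a normal matrix is a polynomial in that matrix. So by \eqref{e:harm}, if $v_1,\dots,v_d$ is a basis of a subspace of $T_yY$ containing $v$, then
\begin{equation}\label{e:normal}
v\text{ is normal}\iff\sum_j\big\Vert[\theta(v),\theta(v_j)^*]\big\Vert^2=0 .
\end{equation}
The right-hand side is a Hermitian form in $v$ with real analytic coefficients. Hence, if one tangent space of a connected complex submanifold contains no nonzero normal vector, the same holds on a dense open subset of that submanifold.

Arguments like the next one go back to Mok \cite{Mok}.

\begin{lemma}\label{l:mok}
Let $W$ be a semisimple local system on $Y$ whose algebraic monodromy is semisimple. Outside a closed subset of $Y$ of measure zero, every normal vector lies in $\ker\theta_W$.
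\end{lemma}

\begin{proof}
Let $Y^1$ be the Zariski open set where the commuting family $\theta_W$ has the largest number of distinct joint eigenvalues. On a small ball in $Y^1$ we have a holomorphic decomposition $W=\bigoplus_jW_j$ into generalized joint eigenspaces. For a partition $P$ of the set of indices and $I\in P$, put $W_I=\bigoplus_{j\in I}W_j$. Let $N_P$ be the real analytic subset of the ball where the $W_I$ are mutually orthogonal. We remove $Y\setminus Y^1$ and all those $N_P$ that are proper subsets.

Let $v$ be normal at a remaining point. The eigenspaces of $\theta_W(v)$ are orthogonal, and they are the $W_I$ for some partition $P$. Thus $N_P$ is the whole ball. An orthogonal holomorphic decomposition is preserved by $\nabla^u$. This one is preserved by $\theta_W$, hence also by $\theta_W^*$, so it is flat.

The flat projector onto $W_I$ extends to the universal cover of $Y$. By analytic continuation, it is a sum of spectral projectors of $\theta_W$ at every point over $Y^1$. It therefore has a finite orbit under $\pi_1(Y)$, and $W_I$ extends to a flat subbundle on a finite \'etale cover. A connected semisimple group has no nontrivial character, so $\det W_I$ has finite monodromy. By (H1), $\tr(\theta_W|_{W_I})=0$. Since $\theta_W(v)$ is scalar on each $W_I$, we get $\theta_W(v)=0$.
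\end{proof}

\section{The Euler form of a Higgs field}\label{s2}

Our aim here is to bound $e(Z)$ from below by the integral of a nonnegative density. The density is computed in \S\,\ref{s2a}, and the bound is proved in \S\,\ref{s2b}.

\subsection{A Gaussian formula}\label{s2a}

Let $V$ be a semisimple local system on a projective manifold $X$. Let $Y\subset X$ be a locally closed complex submanifold of dimension $d$ such that $\theta$ is injective on $TY$. We view $TY$ as a holomorphic subbundle of $\End V$, with the metric induced by $\langle A,B\rangle=\tr(AB^*)$.

Fix $y\in Y$ and coordinates $z_1,\dots,z_d$ that are orthonormal at $y$. Put $\theta_j=\theta(\partial/\partial z_j)$ and
\[
A_{jk}=[\theta_j,\theta_k^*],\qquad B_{jl}=(\nabla^u_{\partial/\partial z_j}\theta_l)^\perp ,
\]
where $\perp$ denotes the projection onto the orthogonal complement of $\theta(T_yY)$. Then $A_{jk}^*=A_{kj}$, and $B_{jl}=B_{lj}$ by \eqref{e:harm}.

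Let $\mu$ be a random self-adjoint element of $\End V_y$, with density proportional to $e^{-\tr\mu^2/2}$. Let $\zeta$ be an independent random element of $\theta(T_yY)^\perp$, with density proportional to $e^{-\Vert\zeta\Vert^2}$. We introduce the scalar matrices
\begin{equation}\label{e:ab}
a_{jk}=\tr(\mu A_{jk}),\qquad b_{jl}=\langle B_{jl},\zeta\rangle .
\end{equation}
The matrix $a$ is Hermitian and $b$ is symmetric.

\begin{theo}\label{t:gauss}
At $y$, the top Chern form of $T^*Y$ is
\begin{equation}\label{e:gauss}
c_d(T^*Y)=\mathbb E\left[\det\begin{pmatrix}a&-b\\ \bar b&\bar a\end{pmatrix}\right]\prod_{s=1}^d\frac{i}{2\pi}dz_s\wedge d\bar z_s .
\end{equation}
It is nonnegative. It is positive if $T_yY$ contains no nonzero normal vector.
\end{theo}

\begin{proof}
Put $S_{jklm}=\tr(A_{jk}A_{lm})=\langle[A_{jk},\theta_l],\theta_m\rangle$. By the Jacobi identity and $[\theta_j,\theta_l]=0$, the element $[A_{jk},\theta_l]$ is symmetric in $j$ and $l$. Hence
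\begin{equation}\label{e:sym}
S_{jklm}=S_{lkjm}.
\end{equation}
By \eqref{e:harm} and the curvature formula for a holomorphic subbundle,
\[
Q_{jklm}:=-\big\langle R^{TY}(\partial_{z_j},\partial_{\bar z_k})\theta_l,\theta_m\big\rangle=S_{jklm}+\langle B_{jl},B_{km}\rangle .
\]
Let $\psi_j,\bar\psi_j,\chi_j,\bar\chi_j$ be odd variables, and let $\int^B$ extract the coefficient of $\prod_s\psi_s\bar\psi_s\chi_s\bar\chi_s$. Since $c_d(T^*Y)=\det(-\frac{i}{2\pi}R^{TY})$, we have
\begin{equation}\label{e:ber}
c_d(T^*Y)=\int^B\exp\Big(\sum Q_{jklm}\psi_j\bar\psi_k\chi_l\bar\chi_m\Big)\cdot\prod_{s=1}^d\frac{i}{2\pi}dz_s\wedge d\bar z_s .
\end{equation}
Consider the even Gaussian element
\[
\sigma=\sum_{j,k}\Big(a_{jk}(\psi_j\bar\psi_k+\chi_j\bar\chi_k)+b_{jk}\psi_j\chi_k-\overline{b_{jk}}\,\bar\psi_j\bar\chi_k\Big).
\]
The covariances are $\mathbb E[a_{jk}a_{lm}]=S_{jklm}$, $\mathbb E[b_{jl}\overline{b_{km}}]=\langle B_{jl},B_{km}\rangle$ and $\mathbb E[b_{jl}b_{km}]=0$. By \eqref{e:sym}, the terms of $\mathbb E[\sigma^2]$ in $\psi\bar\psi\psi\bar\psi$ and in $\chi\bar\chi\chi\bar\chi$ vanish. Thus
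\[
\tfrac12\mathbb E[\sigma^2]=\sum Q_{jklm}\psi_j\bar\psi_k\chi_l\bar\chi_m,\qquad\mathbb E[e^\sigma]=\exp\big(\tfrac12\mathbb E[\sigma^2]\big).
\]
Let $M$ be the block matrix in \eqref{e:gauss}. With $u=(\psi,\bar\chi)$ and $w=(\bar\psi,-\chi)$, we have $\sigma=\sum u_\alpha M_{\alpha\beta}w_\beta$ and $\prod_\alpha u_\alpha w_\alpha=\prod_s\psi_s\bar\psi_s\chi_s\bar\chi_s$. So $\int^Be^\sigma=\det M$, and \eqref{e:gauss} follows from \eqref{e:ber}.

The matrix $M$ commutes with the quaternionic structure $(x,x')\mapsto(-\bar x',\bar x)$ on $\C^{2d}$. Hence $\det M\geqslant0$ for all $(\mu,\zeta)$. For strict positivity, it suffices to find one pair with $\det M\neq0$. Take $\zeta=0$ and $\mu=\sum_jA_{jj}$. By \eqref{e:sym},
\[
\sum_{l,m}a_{lm}v_l\bar v_m=\sum_{j,l,m}S_{ljjm}v_l\bar v_m=\sum_j\big\Vert[\theta(v),\theta_j^*]\big\Vert^2 .
\]
If there is no nonzero normal vector, $a$ is positive definite by \eqref{e:normal}, and $\det M=|\det a|^2>0$.
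\end{proof}

\begin{remark}
The matrices $a$ and $b$ play the role of the symbols of the terms $\theta^{\mathfrak p,2}$ and $\nabla\theta^{\mathfrak p}$ in the element $\sigma_t$ of \cite{BMZ,Ma}. The variable $\zeta$ runs over the set where $\langle\theta,\zeta\rangle$ vanishes on $T_yY$. This is the analogue of the degenerate locus excluded in those papers.
\end{remark}

\subsection{Pulling back the conormal variety}\label{s2b}

Let $Z'\subset X$ be an irreducible subvariety of dimension $d'$ on whose general tangent space $\theta$ is injective. On a suitable resolution $\widehat{Z'}$, the image of $TZ'$ extends to a subbundle $\mathcal T$ of the pullback of $\End V$. We set
\[
e_\theta(Z')=\int_{\widehat{Z'}}c_{d'}(\mathcal T^*).
\]
We compute this integral with the induced metric. On a dense open set the integrand is given by \eqref{e:gauss}, so $e_\theta(Z')\geqslant0$.

\begin{prop}\label{p:cycle}
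Assume that $\theta$ is injective on the general tangent space of every irreducible subvariety of $Z$. Then $e(Z)\geqslant e_\theta(Z)$. In particular, $e(Z)>0$ if the tangent space of $Z$ at some smooth point contains no nonzero normal vector.
\end{prop}

\begin{proof}
Let $\mathcal V$ be the total space of the holomorphic bundle $(\End V)^*$, and let $q$ be its rank. Let $t\colon\mathcal V\to T^*X$ be the transpose of $\theta$. For an irreducible $Z'\subset Z$, let $\Lambda(Z')\subset\mathcal V$ be the closure of the annihilator of $\theta(TZ')$ over the general points of $Z'$. It is irreducible of dimension $q$. It is the birational image of the annihilator of $\mathcal T$, a subbundle of the pullback of $\mathcal V$ with quotient $\mathcal T^*$. So its intersection number with the zero section is $e_\theta(Z')$.

Let $C$ be an irreducible component of $t^{-1}(T_Z^*X)$. Since $T^*X$ is smooth and $T_Z^*X$ has codimension $\dim X$ in it, $\dim C\geqslant q$. As $C$ is conic, its projection is an irreducible subvariety $Z'\subset Z$. Whitney's condition (a) holds at a general point $x\in Z'$, so every covector of $T_Z^*X$ at $x$ annihilates $T_xZ'$. Thus $C\subset\Lambda(Z')$, and equality follows by dimension.

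Hence $t^{-1}(T_Z^*X)$ has the expected dimension, and $\Lambda(Z)$ is one of its components. By \cite[\S\S\,7.1, 8.1]{Fu},
\[
t^![T_Z^*X]=\sum_im_i[\Lambda(Z_i)],\qquad m_i\geqslant1,\quad Z_0=Z .
\]
The composite of the zero section of $\mathcal V$ with $t$ is the zero section of $T^*X$. Intersecting with the zero section therefore gives
\[
e(Z)=\sum_im_i\,e_\theta(Z_i)\geqslant e_\theta(Z).
\]
The last assertion follows from Theorem \ref{t:gauss}.
\end{proof}

\section{Integrality along a morphism}\label{s3}

We show that certain traces are algebraic integers as soon as they are algebraic for \emph{all} local systems on $X$. The statement is given in \S\,\ref{s3a}, the arithmetic input in \S\,\ref{s3b}, and the proof in \S\,\ref{s3c}.

\subsection{The statement}\label{s3a}

Fix a morphism $f\colon Y\to X$ of projective manifolds. A \emph{factor} is a direct summand of the pullback, to a finite \'etale cover of $Y$, of a semisimple local system on $X$. A factor is \emph{strongly irreducible} if it stays irreducible on all further finite \'etale covers. On a suitable cover, every factor is a sum of strongly irreducible ones. We consider two conditions.
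\begin{enumerate}
\item[(A)] For every strongly irreducible factor $V'$, the traces of $\End V'$ are algebraic.
\item[(B)] For every factor $V'$, the traces of $V'$ are algebraic.
\end{enumerate}

\begin{prop}\label{p:int}
If \textup{(A)} or \textup{(B)} holds, then the traces in that condition are algebraic integers.
\end{prop}

All traces of a representation are algebraic (resp.\ integral) if and only if all eigenvalues are. These properties therefore pass to direct summands and can be checked on a subgroup of finite index.

\subsection{Arithmetic local systems}\label{s3b}

Let $X_0/\mathbb F_q$ be a smooth projective reduction of $X$, and let $\ell,\ell'$ be primes not dividing $q$. Specialization gives a homomorphism with dense image from $\pi_1(X)$ to the geometric fundamental group of $X_0$. We pull back lisse sheaves along it, and we allow finite extensions of $\mathbb F_q$ without comment. Let $M$ be the moduli scheme, over a ring of integers, of absolutely irreducible local systems on $X$ of rank $r$ with a given determinant of finite order. We use three results.
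\begin{enumerate}
\item[(I)] Let $z$ be a closed point of $M$, with residue field $k$ of characteristic $\ell\geqslant3$, at which $M_{\rm red}$ is smooth over $\Z$. If $q$ is prime to $|\GL_r(k)|$, there is a lisse $\Qb_\ell$-sheaf on $X_0$ whose pullback is a $\overline\Z_\ell$-point of $M$ specializing to $z$. This is proved in \cite[\S\,2.2]{dJE}, following Drinfeld, from de Jong's conjecture as established by Gaitsgory.
\item[(II)] On a smooth variety over $\mathbb F_q$, an irreducible lisse $\Qb_\ell$-sheaf with determinant of finite order is pure of weight $0$. It has a \emph{companion}, that is, a lisse $\Qb_{\ell'}$-sheaf with the same characteristic polynomials of Frobenius under a chosen isomorphism $\Qb_\ell\cong\Qb_{\ell'}$ \cite{La,Dr}. Every irreducible lisse sheaf is a twist of such a sheaf by a character of the base field \cite[1.3]{De}.
\item[(III)] Let $P,Q$ be lisse and pure of weight $0$ on a smooth projective, geometrically connected variety. They are geometrically semisimple. The dimension of the space of geometric homomorphisms $P\to Q$ is the number of poles of $L(P^\vee\otimes Q,T)$ on the unit circle \cite[3.3, 3.4]{De}.
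\end{enumerate}
By (III), passing to companions preserves geometric irreducibility. Moreover, two such sheaves are geometrically isomorphic if and only if their companions are.

\subsection{The proof of Proposition \ref{p:int}}\label{s3c}

It is enough to treat the factors of an irreducible local system $V$ on $X$. After twisting $V$ by an element of the identity component of $\mathrm{Hom}(\pi_1(X),\C^*)$, its determinant has finite order. Under (A), such a twist does not change $\End V'$. Under (B), it does not change $f^*V$, because a connected family of characters with algebraic values on $\pi_1(Y)$ is constant there.

Fix $r$ and $m$. Let $M$ now be the union of the moduli schemes above, over all determinants whose $m$-th power is trivial. We enlarge the base ring so that the components of its generic fibre are geometrically irreducible.

\emph{Step 1: a locally constant invariant.} Under (B), let $Y'=Y$ and let $s(V)$ be the character of $f^*V$. It has algebraic values for every $V\in M(\C)$, so it is constant on each component of $M_\C$.

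Under (A), choose on each component a complex point that is generic over $\Qb$. Choose a finite \'etale cover $Y'\to Y$ on which all these finitely many local systems split into strongly irreducible factors. For $V\in M(\C)$, decompose $V|_{Y'}=\bigoplus_jV_j$ into irreducibles, repeated according to multiplicity. Let $s(V)$ be the character of $\bigoplus_j\End V_j$.

We claim that $s$ is again constant on each component. At the chosen generic point, write $V_j=\chi_j\otimes\sigma_j$, where $\chi_j$ has rank one and $\det\sigma_j$ has finite order. By (A), the ratios of the eigenvalues of each $\sigma_j(\gamma)$ are algebraic. So the eigenvalues are algebraic, and $\sigma_j$ is defined over $\Qb$. Consider the morphism
\[
(\chi'_j)_j\longmapsto\bigoplus_j\chi'_j\otimes\sigma_j
\]
from tuples of characters of $\pi_1(Y')$ to the character variety of $Y'$. It is proper, since the eigenvalues of the sum at $\gamma^{\pm1}$ bound each $\chi'_j(\gamma)^{\pm1}$. Its image is thus closed and defined over $\Qb$. It contains the restriction of the generic point, hence the restriction of every point of the component. This proves the claim. It also shows that all the $V_j$ are strongly irreducible for every $V\in M(\C)$.

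In both cases $\mathcal S=s(M(\C))$ is a finite set of functions $\pi_1(Y')\to\Qb$.

\emph{Step 2: counting.} Fix a prime $\ell'$ and an embedding $\Qb\subset\Qb_{\ell'}$. For a large prime $\ell$ and an embedding $\Qb\subset\Qb_\ell$, each component of the generic fibre of $M$ specializes to a point $z$ as in (I). Choose a smooth projective reduction $Y'_0\to X_0$ of $Y'\to X$ in sufficiently large characteristic. By (I), each $c\in\mathcal S$ equals $s(P_c)$ for some geometrically irreducible lisse $\Qb_\ell$-sheaf $P_c$ on $X_0$. After a twist, $\det P_c$ has finite order.

Let $P'_c$ be its $\ell'$-adic companion. It is geometrically irreducible, and $(\det P'_c)^m$ is geometrically trivial. So it defines a point of $M(\Qb_{\ell'})$ with bounded monodromy. Thus $c'=s(P'_c)$ belongs to $\mathcal S$ and has $\ell'$-integral values.

The map $c\mapsto c'$ is injective. Under (B), this follows from (III) applied to the pullbacks to $Y'_0$. Under (A), extend $\mathbb F_q$ so that the irreducible constituents $P_{c,j}$ of $P_c|_{Y'_0}$ are geometrically irreducible. By (II) and Chebotarev's theorem, the constituents of $P'_c|_{Y'_0}$ are their companions, up to twists by characters of the base field. Hence the two sums of endomorphism sheaves are companions, pure of weight $0$, and (III) applies again.

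Since $\mathcal S$ is finite, $c\mapsto c'$ is onto. Every element of $\mathcal S$ is therefore integral at the chosen place of $\Qb$. The place was arbitrary, so the proposition follows.\qed

\section{The leaves of a Higgs field}\label{s4}

We keep the morphism $f\colon Y\to X$. The goal is to find a factor whose Higgs field defines an algebraic foliation. The result is stated in \S\,\ref{s4a}. Three sources of such factors are treated in \S\S\,\ref{s4b}--\ref{s4d}, and they are combined in \S\,\ref{s4e}.

\subsection{Algebraic leaves}\label{s4a}

Let $W$ be a semisimple local system on $Y$. The semipositive form $\beta=i\tr(\theta_W\wedge\theta_W^*)$ is closed by \eqref{e:harm}, and its kernel is $\ker\theta_W$. So $\ker\theta_W$ is a holomorphic foliation on the Zariski open set $Y^\circ$ where $\theta_W$ has maximal rank.

\begin{defi}
We say that $W$ has \emph{algebraic leaves} if $\theta_W\neq0$ and if, for all $y$ in a subset of $Y^\circ$ of positive measure, the leaf through $y$ is Zariski open in a subvariety of $Y$.
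\end{defi}

This holds when $\ker\theta_W=\ker dg$ for a nonconstant holomorphic map $g$ from $Y$ to a complex manifold.

\begin{theo}\label{t:leaves}
If some factor has infinite monodromy, then some factor $W$ has algebraic leaves. If some factor has nonabelian algebraic monodromy, we can moreover take the algebraic monodromy of $W$ to be semisimple.
\end{theo}

\subsection{Representations with a nonreal trace}\label{s4b}

The next lemma is a variant of Zuo's factorization theorem \cite{Zuo}. We give a direct proof.

\begin{lemma}\label{l:killing}
Let $G$ be a complex simple group of adjoint type, with Lie algebra $\fg$. Let $\tau\colon\pi_1(Y)\to G$ be Zariski dense, and assume that $W=\mathrm{Ad}\circ\tau$ has a nonreal trace. Then $W$ has algebraic leaves.
\end{lemma}

\begin{proof}
Let $K\subset G$ be a maximal compact subgroup. The traces of $K$ on $\fg$ are real, so $\theta_W\neq0$. The metric of $W$ comes from an equivariant pluriharmonic map $\widetilde Y\to G/K$ \cite{Co}, and we regard $\theta_W$ as a form $\theta$ with values in $\fg$. For $|\lambda|=1$, (H2) gives a representation $\tau_\lambda$ into $G$. It also gives a real analytic $\tau_\lambda$-equivariant map $F_\lambda\colon\widetilde Y\to G/K$ with differential $\lambda\theta+\bar\lambda\theta^*$.

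Fix $\lambda\neq1$ close to $1$, so that $\mathrm{Ad}\circ\tau_\lambda$ is irreducible and has a nonreal trace. Put
\[
F=(F_1,F_\lambda)\colon\widetilde Y\longrightarrow\Sigma=(G/K)^2 .
\]
Since $\lambda^2\neq1$, the kernel of $dF$ is the real subspace underlying $\ker\theta$. Let $\widetilde Y^\circ$ be the preimage of $Y^\circ$. It is connected, and $F$ has constant rank on it.

\emph{Step 1: no Killing field is tangent to the image of $F$.} Let $\mathfrak h$ be the space of $\xi\in\fg\oplus\fg$ whose vector field on $\Sigma$ lies in the image of $dF$ at every point of $\widetilde Y^\circ$. By analyticity, it is enough to check this on a nonempty open subset. The real subspace $\mathfrak h$ is stable under $(\tau_1,\tau_\lambda)$.

Suppose that $\mathfrak h\neq0$. Its projection to one of the two summands is a nonzero invariant real subspace of $\fg$. By irreducibility, this subspace is $\fg$ or a real form of $\fg$. The nonreal trace excludes a real form. Hence $F_1$ or $F_\lambda$ is a submersion on $\widetilde Y^\circ$.

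This means that $\fg=\mathfrak a+\mathfrak a^*$, where $\mathfrak a=\theta(T_yY)$ is abelian. Then $[\fg,\fg]=[\mathfrak a,\mathfrak a^*]$ is orthogonal to both $\mathfrak a$ and $\mathfrak a^*$ for the Killing form. This is impossible, as $\fg$ is simple (compare the rank bounds of Carlson--Toledo \cite{CT}). So $\mathfrak h=0$.

\emph{Step 2: leaves meet a transversal in boundedly many points.} Let $D\subset Y^\circ$ be a small polydisc transverse to the foliation and of complementary dimension, and lift it to $\widetilde Y$. Then $F$ embeds $D$ as a real analytic submanifold $N\subset\Sigma$. Let $D_1\Subset D$ be a smaller polydisc. Let $\mathcal E$ be the set of $g\in G^2$ that map the germ of $N$ at a point of $F(\overline{D_1})$ onto its germ at a point of $F(\overline{D_1})$. It is relatively compact, since $G^2$ acts properly on $\Sigma$.

We claim that $\mathcal E$ is finite. Otherwise there are distinct elements $g_i\in\mathcal E$ converging to some $g$, with corresponding points $x_i\to x$ in $N$. Let $\Phi$ be an analytic submersion defined near $gx$ with zero set $N$. Let $N_0$ be a small connected neighbourhood of $x$ in $N$. For large $i$, the function $\Phi\circ g_i$ vanishes on $N_0$ near $x_i$, hence on all of $N_0$. So does $\Phi\circ g$. Write $g_i=g\exp\xi_i$, and let $\xi\neq0$ be a limit point of $\xi_i/|\xi_i|$. The derivative of $\Phi\circ g$ along $\xi$ vanishes on $N_0$, so $\xi$ is tangent to $N_0$. Thus $\xi\in\mathfrak h$, contradicting Step 1.

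By the rank theorem, the germ of the image of $F$ is constant along each leaf in $\widetilde Y^\circ$. So if $y,y'\in D_1$ lie on one leaf of $Y^\circ$, then $F(y')=gF(y)$ for some $g\in\mathcal E$. Every leaf therefore meets $D_1$ in at most $|\mathcal E|$ points.

\emph{Step 3: finite volume.} Let $k$ be the rank of $\theta$ on $Y^\circ$, let $d=\dim Y$, and let $\omega$ be a K\"ahler form. The closed form $\beta^k$ defines an invariant transverse measure. Denote by $\mathcal L_y$ the leaf through $y$. By Fubini's theorem and Step 2,
\[
\int_{y\in D_1}\Big(\int_{\mathcal L_y}\omega^{d-k}\Big)\beta^k\leqslant|\mathcal E|\int_Y\beta^k\wedge\omega^{d-k}<\infty .
\]
So almost every leaf through $D_1$ has finite volume. Such a leaf contains only finitely many plaques of each relatively compact foliation chart, and is therefore closed in $Y^\circ$. By Bishop's extension theorem \cite{Bi} and Chow's theorem, its closure is a subvariety of $Y$.
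\end{proof}

\subsection{Representations with integral traces}\label{s4c}

\begin{lemma}\label{l:vhs}
Let $W$ be a semisimple local system on $Y$ with infinite monodromy and with traces in $\Z$. Assume that every $W_\lambda$ has algebraic traces. Then $W$ has algebraic leaves on a finite \'etale cover.
\end{lemma}

\begin{proof}
The traces of $W_\lambda$ are continuous in $\lambda$ and algebraic, hence constant. So $W_\lambda\cong W$, and (H3) applies.

The monodromy group $\Gamma$ spans a semisimple algebra, on which the trace form is nondegenerate. The elements of $\Gamma$ pair integrally with a basis of this algebra chosen in $\Gamma$. Thus $\Gamma$ is discrete. Being infinite, it is not relatively compact, so $\theta_W\neq0$.

After passing to a finite \'etale cover, $\Gamma$ is torsion-free. The period map then descends to a holomorphic map $g$ from $Y$ to the quotient of the period domain by $\Gamma$, and $\ker dg=\ker\theta_W$.
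\end{proof}

\subsection{Factors of rank one}\label{s4d}

The following argument is in the spirit of Simpson \cite{Si2}.

\begin{lemma}\label{l:torus}
If some factor of rank one takes a transcendental value, then some factor has algebraic leaves.
\end{lemma}

\begin{proof}
We may assume that this factor is defined on $Y$. Let $\mathcal X$ be the set of factors of rank one on $Y$. It is a subgroup of $\mathrm{Hom}(\pi_1(Y),\C^*)$. A character lies in $\mathcal X$ if and only if it is a subrepresentation of the pullback of some representation of $\pi_1(X)$. So $\mathcal X$ is a countable union of irreducible constructible sets.

Let $T$ be the largest algebraic subtorus contained in $\mathcal X$. For each of these constructible sets $C$, the group generated by $CC^{-1}$ is a subtorus. Hence $\mathcal X/T$ is countable. On the other hand, $\mathcal X$ is stable under $\mathrm{Aut}(\C)$ and has a transcendental point, so it is uncountable. Thus $T\neq1$.

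For $\chi\in T$, the connected family $\chi_\lambda$ of (H2) lies in $\mathcal X$, hence in $T$. The subspace $U=\log|T|\subset H^1(Y,\R)$ is nonzero and defined over $\Q$. Up to a fixed sign, $\log|\chi_\lambda|$ is the class of $\lambda\theta_\chi+\overline{\lambda\theta_\chi}$. So $U$ is a sub-Hodge structure, and $U^{1,0}$ is spanned by finitely many forms $\theta_{\chi_j}$ with $\chi_j\in T$.

Let $g$ be the map from $Y$ to the corresponding quotient of its Albanese variety. The factor $W=\bigoplus_j\chi_j$ satisfies $\ker\theta_W=\ker dg$.
\end{proof}

\subsection{The proof of Theorem \ref{t:leaves}}\label{s4e}

The class of factors is stable under sums, tensor products, duals, $\mathrm{Aut}(\C)$ and the operation $W\mapsto W_\lambda$. By (H2), the last operation preserves strong irreducibility. If a local system has algebraic traces, they generate a number field. By its \emph{norm} we mean the direct sum of its conjugates under automorphisms of $\C$ representing the embeddings of that field.

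Suppose first that (A) fails for a strongly irreducible factor $V'$. Pass to a finite \'etale cover on which the Zariski closure $H$ of the monodromy of $V'$ is connected. The weights of $\End V'$ lie in the root lattice of $H$. So the monodromy has a transcendental eigenvalue, and hence a transcendental trace, on some simple ideal $\fg\subset\mathrm{Lie}\,H\subset\End V'$. After an automorphism of $\C$, this trace is nonreal. Lemma \ref{l:killing} then gives a factor with algebraic leaves and simple algebraic monodromy.

Suppose next that (A) holds and that some factor has nonabelian algebraic monodromy. There is then a strongly irreducible factor $V'$ of rank at least $2$. Let $W$ be the norm of $\End V'$. Its algebraic monodromy is semisimple and nontrivial. Its traces lie in $\Z$ by Proposition \ref{p:int}, and the $W_\lambda$ have algebraic traces by (A). Lemma \ref{l:vhs} applies.

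In the remaining case, all strongly irreducible factors have rank one. If (B) fails, we use Lemma \ref{l:torus}. If (B) holds, we apply Proposition \ref{p:int} and Lemma \ref{l:vhs} to the norm of a factor with infinite monodromy.\qed

\section{The strict positivity of Euler characteristics}\label{s5}

In \S\,\ref{s5a} we construct a local system to which Proposition \ref{p:cycle} applies. The three main theorems are deduced in \S\,\ref{s5b}.

\subsection{Higgs fields without normal directions}\label{s5a}

\begin{theo}\label{t:enough}
Let $X$ be a projective manifold, and let $\rho$ be semisimple and large on an irreducible subvariety $Z$.
\begin{enumerate}
\item There is a semisimple local system on $X$ whose Higgs field is injective on the general tangent space of $Z$.
\item If $\Ab(Z)$ has measure zero, there is a semisimple local system on $X$ for which $T_zZ$ contains no nonzero normal vector, for all $z$ in a dense open subset of $Z_{\rm reg}$.
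\end{enumerate}
\end{theo}

\begin{proof}
We use induction on $\dim Z$, the case of a point being trivial. In both parts it suffices to obtain the property at one smooth point; for (2), this is the observation after \eqref{e:normal}.

Let $f\colon Y\to Z$ be a resolution. The monodromy of $\rho$ on $Y$ is infinite. In case (2), $H_Z$ is nonabelian, since otherwise $\Ab(Z)=Z$. By Theorem \ref{t:leaves}, after replacing $Y$ by a finite \'etale cover, there is a semisimple local system $V$ on $X$ such that $f^*V$ has a summand $W$ with algebraic leaves. In case (2), the algebraic monodromy of $W$ is semisimple.

Let $\Omega\subset Y^\circ$ be the open set where $f$ is a local isomorphism onto $Z_{\rm reg}$. In case (2), we also remove from $\Omega$ the closed null set of Lemma \ref{l:mok}. By Fubini's theorem, almost every leaf meets a given null set in a set of leafwise measure zero. So we can choose an algebraic leaf $\mathcal L$ that meets $\Omega$ and, in case (2), meets $f^{-1}(\Ab(Z))$ in a null subset of $\mathcal L$.

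Put $Z_1=f(\overline{\mathcal L})$. Since $\theta_W\neq0$, we have $\dim Z_1<\dim Z$. The representation $\rho$ is large on $Z_1$, and in case (2) the set $\Ab(Z_1)\subset\Ab(Z)\cap Z_1$ is null in $Z_1$. The induction hypothesis gives a local system $V_1$ that has the required property on a dense open subset of $Z_1$. Choose $y\in\mathcal L\cap\Omega$ whose image $z$ lies in this subset, and identify $T_yY$ with $T_zZ$.

We check that $V\oplus V_1$ has the required property at $z$. In case (1), a vector $v$ in the kernel of its Higgs field satisfies $\theta_W(v)=0$. In case (2), a normal vector $v$ for $V\oplus V_1$ is normal for $W$ by (H1), so again $\theta_W(v)=0$ by Lemma \ref{l:mok}. In both cases $v\in T_y\mathcal L=T_zZ_1$, and the choice of $V_1$ gives $v=0$.
\end{proof}

\subsection{The proofs of the main theorems}\label{s5b}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply Theorem \ref{t:enough}\,(1) to $Z$. The points where $Z$ is singular, or where the resulting Higgs field is not injective on $TZ$, form a proper subvariety. Apply the theorem to each of its components, and continue. After finitely many steps we obtain a partition of $Z$ into smooth locally closed subvarieties, and a direct sum $V$ of semisimple local systems whose Higgs field is injective on the tangent bundle of each piece. Every irreducible subvariety of $Z$ lies generically in one piece. So $V$ satisfies the hypothesis of Proposition \ref{p:cycle}.

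Now add to $V$ the local system given by Theorem \ref{t:enough}\,(2). The hypothesis still holds, and some tangent space of $Z$ contains no nonzero normal vector. Proposition \ref{p:cycle} gives $e(Z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We use the following fact: for a dominant morphism from a smooth connected variety to a normal variety, the induced map of fundamental groups has image of finite index \cite[Chapter 2]{Ko}. In particular, if $Z'\subset Z$, then $H_{Z'}$ is conjugate to a subgroup of $H_Z$.

Passing from $\rho$ to its semisimplification divides $H_Z$ by a unipotent normal subgroup. This subgroup is trivial, as $H_Z$ is semisimple. So the groups $H_{Z'}$ for $Z'\subset Z$ are unchanged, and we may assume that $\rho$ is semisimple.

It remains to see that $\Ab(Z)$ is null. The irreducible subvarieties of $Z$ form countably many algebraic families. After stratifying and resolving, each family is given by a smooth projective morphism $\mathcal U\to S$ with connected fibres over a smooth connected base, together with a map $\mathcal U\to Z$ sending the fibres birationally onto the members. The families that do not dominate $Z$ sweep out a null set.

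If $\mathcal U\to Z$ is dominant, it factors through the normalization of $Z$, so the algebraic monodromy of $\rho$ on $\mathcal U$ is $H_Z$. The fundamental group of a fibre has normal image in $\pi_1(\mathcal U)$. For a member $Z'$ of positive dimension, $H_{Z'}$ is therefore a nontrivial connected normal subgroup of $H_Z$, and it is not abelian. Hence $\Ab(Z)$ is null, and Theorem \ref{t2} gives $e(Z)>0$.

Finally, let $\rho$ be large and let $\mathcal P$ be perverse. Its characteristic cycle is $\sum n_iT^*_{Z_i}X$ with $n_i>0$, and the $Z_i$ include the components of its support. By \cite{Ka}, $\chi(X,\mathcal P)=\sum n_ie(Z_i)$. All terms are nonnegative by \cite{DW}, and the term of $Z$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For (1), we may pass to a finite \'etale cover and assume that the image of $\rho$ is torsion-free with connected Zariski closure. By Campana--Claudon--Eyssidieux \cite[Th\'eor\`eme 1]{CCE}, the Shafarevich morphism of $\rho$ exists and its target is projective. It is finite because $\rho$ is large, so $X$ is projective. We apply Theorem \ref{t1} with $Z=X$.

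For (2), if $\pi_1(X)$ has a nontrivial abelian normal subgroup, then $\chi(X)=0$ by \cite{Ro}. Otherwise it has no nontrivial solvable normal subgroup. It then meets the solvable radical of its Zariski closure trivially. Dividing by this radical gives a faithful representation $\rho$ with $H_X$ semisimple.

This representation is large. Indeed, suppose that it had finite monodromy on a resolution of a subvariety $Z$ of positive dimension. A finite \'etale cover of this resolution would lift to the universal cover of $X$, where the K\"ahler form is exact. Then $Z$ would have volume zero, which is impossible. So (1) applies.
\end{proof}

\end{document}
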